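# Unstable negative Einstein metrics, and four-manifolds with Einstein metrics of both signs

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge4$ we construct closed Einstein manifolds of negative scalar curvature that are linearly unstable. This disproves the conjecture that closed Einstein manifolds of nonpositive scalar curvature are stable. The same construction gives infinitely many negative Einstein metrics on $\#5(S^2\times S^2)$. This smooth four-manifold therefore carries Einstein metrics of both signs, and its Einstein moduli space has infinitely many components. We also obtain closed simply connected negative Einstein five-manifolds.

## 1. Introduction

The second variation of the Einstein–Hilbert action is governed by the operator $P=\nabla^*\nabla-2\mathring R$. The *coindex* of a closed Einstein manifold is the number of negative eigenvalues of $P$ on trace-free, divergence-free (TT) tensors. The metric is *unstable* if its coindex is positive.

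### Previous results

The linear stability of compact symmetric spaces was determined by Koiso [Ko], Semmelmann–Weingart [SW] and Schwahn; see the survey [SS]. Many unstable Einstein metrics are known, but on closed manifolds all known examples have positive scalar curvature. In the negative case the coindex vanishes for locally symmetric and negatively curved metrics [Ko], and for Kähler–Einstein metrics [DWW]. It is conjectured that every closed Einstein manifold of nonpositive scalar curvature is stable [SS, §2].

Up to products and coverings, the known closed negative Einstein manifolds are locally symmetric, Kähler, Dehn fillings (Anderson [An1], Bamler [Ba]), or branched covers (Fine–Premoselli [FP] and later work listed in [Oz]). The simply connected ones are Kähler.

Besse [Be] asked whether one closed manifold can carry Einstein metrics of both signs. Catanese and LeBrun [CL] found examples in dimensions $8,12,\dots$; see LeBrun–Li [LL] for recent ones. Their four-dimensional pairs are homeomorphic but not diffeomorphic. Positive Einstein metrics on all $\#k(S^2\times S^2)$ were recently constructed by Ozuch [Oz], Li–Sun (see [CS]), Broder–Lafuente [BL] and Chu–Stern [CS].

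Einstein moduli spaces with infinitely many components are known in higher dimensions, starting with dimension five [WZ]. To my knowledge none was known on a closed four-manifold.

### New results

**Theorem A.** *For every $n\ge4$ there are closed Einstein $n$-manifolds with negative scalar curvature and arbitrarily large coindex.*

**Theorem B.** *Let $m\ge1$, and let $M$ be $\#5m(S^2\times S^2)$ or $5m\,\mathbb{CP}^2\#5m\,\overline{\mathbb{CP}}{}^2$, with the standard smooth structure. Then $M$ carries a sequence of unstable metrics with $\mathrm{Ric}=-3g$ whose volumes strictly increase to $8\pi^2m/3$. They converge in the pointed sense to a cusped hyperbolic manifold. Consequently:*

1. *the Einstein moduli space of $M$ has infinitely many connected components;*
2. *$\#5m(S^2\times S^2)$ carries Einstein metrics of both positive and negative scalar curvature.*

**Theorem C.** *There are closed simply connected Einstein five-manifolds with negative scalar curvature.*

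Products with Kähler–Einstein hypersurfaces then give simply connected examples in all odd dimensions $n\geq 9$. The Ricci-flat case of the stability conjecture is not addressed here.

All three theorems follow from one gluing theorem. Let $N$ be a connected complete hyperbolic $n$-manifold of finite volume, $n\ge4$, with $k\ge1$ cusps whose cross-sections are tori $\mathbb R^{n-1}/\Lambda_j$. Choose any $u_j,v_j$ forming part of a basis of $\Lambda_j$. For a positive integer $L$, let $N_L$ be the Dehn filling of $N$ along the slopes
$$\sigma_j=u_j+Lv_j .$$
Translation along $v_j$ defines a free circle action on the $j$-th filled cusp. Let $M_L$ be obtained from $N_L$ by surgery on one orbit in each filled cusp, using an invariant framing. Then
$$\pi_1(M_L)=\pi_1(N)/\langle\!\langle u_1,v_1,\dots,u_k,v_k\rangle\!\rangle. \tag{1.1}$$

**Theorem 1.** *For all large $L$, the manifold $M_L$ has a metric $g_L$ with $\mathrm{Ric}=-(n-1)g_L$ and coindex at least $k$. The metrics $g_L$ converge to the hyperbolic metric on compact subsets of $N$. For some $c>0$,*
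$$\mathrm{Vol}(M_L,g_L)=\mathrm{Vol}(N)-(c+o(1))L^{1-n}.$$

There is no length condition on $u_j$ and $v_j$. This is why $M_L$ can be simply connected.

Near the core of a filled cusp, the $v_j$-orbits have length of order $L^{-2}$, while the transverse geometry has scale $L^{-1}$. We replace a neighbourhood of one orbit by a small Riemannian Schwarzschild space. The only obstructions come from translating this black hole, and we remove them by maximizing a reduced action over its position.

Gluing Schwarzschild metrics into Einstein manifolds was proposed by Anderson [An2, §7]. For static gluings with positive cosmological constant, and references to Hintz's Lorentzian gluings, see [St]. Section 4 reproves the case of Anderson's Dehn filling theorem that we need, with estimates. The finite-dimensional reduction follows the usual variational Lyapunov–Schmidt scheme.

**Conventions.** We write $\Delta=\nabla^*\nabla$, $\delta=-\mathrm{div}$ and $\delta^*\omega=\frac12\mathcal L_\omega g$, and normalize $\mathring Rg=\mathrm{Ric}$. Put
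$$q=n-3,\qquad a=q-\tfrac14,\qquad b=\tfrac25(n-1).$$
Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ are independent of $L$ and of the positions of the black holes. When $\mathrm{Ric}=-(n-1)g$ we have the standard identities
$$\mathrm{tr}\,Ph=(\Delta+2(n-1))\,\mathrm{tr}\,h,\qquad \delta Ph=(\Delta+n-1)\,\delta h. \tag{1.2}$$

## 2. The gauge-fixed action

On a closed $n$-manifold put
$$E(g)=\mathrm{Ric}_g+(n-1)g,\qquad \mathcal S(g)=\int\big(\mathrm{scal}_g+(n-1)(n-2)\big)\,dv_g .$$
The critical points of $\mathcal S$ are the solutions of $E(g)=0$. At such a point $\mathcal S=-2(n-1)\mathrm{Vol}$.

Fix a reference metric $\hat g$, used for all operators and integrals in this section, and write $E=E(\hat g)$. Let $Ih=h-\frac12(\mathrm{tr}\,h)\hat g$ and $B=\delta I$. Define
$$F(h)=\mathcal S(\hat g+h)-\tfrac12\int|Bh|^2,$$
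and define $\mathcal N(h)$ by $dF_h(\dot h)=-\frac12\int\langle I\mathcal N(h),\dot h\rangle$. The formula $\mathrm{Ric}'(h)=\frac12\Delta_Lh-\delta^*Bh$, with $\Delta_L$ the Lichnerowicz Laplacian, gives
$$\mathcal N(h)=2E+Ph+E*h+\mathcal R(h). \tag{2.1}$$
Here $\mathcal R(h)$ is a sum of contractions $h*\nabla^2h$, $\nabla h*\nabla h$, $\mathrm{Rm}*h*h$ and $h*h$, with coefficients analytic in $h$.

Let $s\lesssim1$, $w$ and $\mu$ be positive functions. Assume that on each ball $B(x,cs(x))$ they vary by bounded factors and $|\nabla^l\mathrm{Rm}|\le C_ls^{-2-l}$. Assume also
$$s^2\mu\lesssim w\lesssim1,\qquad w^2\lesssim s^2\mu. \tag{2.2}$$
We measure local Hölder norms at $x$ after pulling back by $\exp_x$ to a ball of radius $cs(x)$, weighting each derivative by $s(x)$. Set
$$\|h\|_2=\sup w^{-1}|h|_{C^{2,\alpha}},\qquad \|f\|_0=\sup\mu^{-1}|f|_{C^{0,\alpha}}.$$
Schauder estimates, which need no injectivity radius bound in this form, give
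$$\|h\|_2\lesssim\sup(|h|/w)+\|Ph\|_0. \tag{2.3}$$

**Lemma 2.** *Let $\mathcal O$ be a finite-dimensional space of smooth trace-free tensors, with $L^2$-orthogonal complement $\mathcal O^\perp$. Suppose that*
$$\|h\|_2\lesssim\|Ph-\mathbf o\|_0\qquad(h\in\mathcal O^\perp,\ \mathbf o\in\mathcal O). \tag{2.4}$$
*If $\|E\|_0$ is small enough, then in a ball of fixed small radius in $\mathcal O^\perp$ there is a unique $h$ with $\mathbf o:=\mathcal N(h)\in\mathcal O$. It is smooth, the linearized problem at $h$ is invertible, and $\|h\|_2\lesssim\|E\|_0$. With $\omega=Bh$ and $\mathcal T=\mathbf o-2I\delta^*\omega$, we have*
$$d\mathcal S_{\hat g+h}(\dot g)=-\tfrac12\int\langle\mathcal T,\dot g\rangle, \tag{2.5}$$
$$\int(|\nabla\omega|^2+|\omega|^2)\lesssim\int\big((|E|+|\nabla h|^2)|\omega|^2+|\mathbf o|^2\big), \tag{2.6}$$
$$|F(h)-\mathcal S(\hat g)|\lesssim\|h\|_2\int|E|w+\|h\|_2^3\int w^3s^{-2}. \tag{2.7}$$

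*Proof.* The map $P:C^{2,\alpha}\cap\mathcal O^\perp\to C^{0,\alpha}/\mathcal O$ has index zero, so (2.4) gives a uniformly bounded inverse. By (2.2),
$$\|E*h\|_0\lesssim\|E\|_0\|h\|_2,\qquad \|\mathcal R(h)-\mathcal R(h')\|_0\lesssim(\|h\|_2+\|h'\|_2)\|h-h'\|_2 .$$
The contraction principle and elliptic regularity give $h$. Equation (2.5) follows from the definitions, since $B^*=I\delta^*$.

By diffeomorphism invariance, (2.5) vanishes for $\dot g=\mathcal L_\omega(\hat g+h)=2\delta^*\omega+\mathcal L_\omega h$. Since $2B\delta^*=\Delta-\mathrm{Ric}$, this says
$$2\int\big(|\nabla\omega|^2-\mathrm{Ric}(\omega,\omega)\big)=\int\big(2\langle\mathbf o,\delta^*\omega\rangle+\langle\mathcal T,\mathcal L_\omega h\rangle\big).$$
Now $|\mathcal L_\omega h|\lesssim|\omega||\nabla h|+|h||\nabla\omega|$ and $|h|$ is small. Cauchy–Schwarz gives (2.6).

Finally, $\int\langle I\mathcal N(h),h\rangle=0$ and
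$$\mathcal N(th)=2(1-t)E+t\mathcal N(h)+\mathcal R(th)-t\mathcal R(h).$$
Integrating $dF_{th}(h)$ over $0\le t\le1$ gives (2.7). ∎

By (2.5), the metric $\hat g+h$ is Einstein if $\mathbf o=0$ and $\omega=0$.

## 3. The Schwarzschild space

Let $S=\mathbb R^2\times S^{n-2}$ carry the complete Ricci-flat metric
$$g_S=V\,d\tau^2+V^{-1}dr^2+r^2g_{S^{n-2}},\qquad V=1-t,\quad t=r^{-q},$$
where $r\ge1$, $\tau\in\mathbb R/\beta\mathbb Z$ and $\beta=4\pi/q$. On $\{r>1\}$ we use coordinates $(\tau,x)$ with $x\in\mathbb R^{n-1}$ and $|x|=r$. The metric is asymptotic to $g_0=d\tau^2+|dx|^2$. For real $c$,
$$\Delta r^{-c}=\big(c(q-c)+c^2t\big)r^{-c-2}. \tag{3.1}$$

The equation $(r^{n-2}VH')'=(n-2)r^{n-4}H$ has a positive increasing solution that is smooth at $r=1$. At infinity it has a regular singular point, with leading behaviours $r$ and $r^{2-n}$. We can therefore normalize $H=r+O(r^{1-q})$, with corresponding derivative bounds.

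The functions $H_i=H(r)x_i/r$ are harmonic, and $\nabla H_i=\partial_i+O(r^{-q})$. Hence
$$\kappa_i=\nabla^2H_i=O(r^{-q-1}),\qquad 1\le i\le n-1,$$
are square-integrable TT solutions of $P\kappa_i=0$. They are linearly independent because $S$ has no nonzero parallel vector field.

Let $\mathcal D$ be the space of smooth symmetric two-tensors with $|h|+r|\nabla h|=O(r^{-a})$. Since $2a>q$, the form
$$Q(h)=\int\big(|\nabla h|^2-2\langle\mathring Rh,h\rangle\big)$$
is defined on $\mathcal D$, and the boundary terms at infinity below vanish.

**Proposition 3.** *The form $Q$ is negative on some compactly supported tensor. The kernel of $P$ in $\mathcal D$ is spanned by the $\kappa_i$.*

The first assertion is known [GPY, De]. We prove both.

*Proof.* The curvature operator is diagonal. The sectional curvatures of the $(r,\tau)$-plane, the mixed planes and the sphere planes are respectively
$$\frac{q(q+1)t}{2r^2},\qquad-\frac{qt}{2r^2},\qquad\frac t{r^2}.$$
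Write $g_S=g'+g''$, where $g''$ is the sphere part, and let $T$ be $(n-2)g'-2g''$ normalized to unit length. Decompose orthogonally
$$h=fT+\xi+\eta,$$
where $\xi$ is the mixed part. The operator $2\mathring R$ preserves this decomposition. It equals $q(q+3)t/r^2$ on $T$ and $qt/r^2$ on $\xi$, and it is nonpositive on $\eta$.

The decomposition is parallel in the $r$ and $\tau$ directions. For unit $e$ tangent to the sphere, $\nabla_eT$ is a multiple of $dr\odot e$ of squared length $\frac n{n-2}V/r^2$. In particular $|\nabla T|^2=nV/r^2$, and direct integration gives
$$Q(r^{-n}T)=-\beta|S^{n-2}|\,\frac q{n+3}<0.$$
Cutting off proves the first assertion.

We claim that $Q$ is positive definite on the subspace of $\mathcal D$ defined by
$$\int fY\,t^2r^{-2}\,dv=0\quad\text{for all spherical harmonics $Y$ of degree $\le1$}. \tag{3.2}$$
This subspace has codimension $n$, and $Q\le0$ on $\ker P\oplus\mathbb R\,r^{-n}T$. So the claim gives $\dim\ker P\le n-1$, as required.

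We use two radial Hardy inequalities, for $\phi=f,\xi,\eta$ and any real $c$:
$$\int V|\nabla_r\phi|^2\ge\int\big(c(q-c)+c^2t\big)\frac{|\phi|^2}{r^2}, \tag{3.3}$$
$$\int\Big(V|\nabla_r\phi|^2+\frac{V'^2}{4V}|\phi|^2\Big)\ge\int\big(c(q-c)+(c^2+cq)t\big)\frac{|\phi|^2}{r^2}. \tag{3.4}$$
They follow by expanding $\int V\psi^2|\nabla_r(\phi/\psi)|^2\ge0$ with $\psi=r^{-c}$ and $\psi=V^{1/2}r^{-c}$. If the left side of (3.4) is finite, then $\phi$ vanishes at $r=1$, so there is no boundary term there.

Let $\nabla''$ denote differentiation along the spheres. The $T$-component of $\nabla''h$ gives, for $0\le\vartheta<1$,
$$|\nabla''h|^2\ge\vartheta|\nabla''f|^2-\frac\vartheta{1-\vartheta}\,\frac n{n-2}\,\frac V{r^2}|\xi|^2. \tag{3.5}$$

Using the group $SO(2)\times SO(n-1)$, split $h$ into three $Q$-orthogonal pieces, treated in turn below. In every case (3.3) with $c=q$ leaves a strictly positive coefficient for $|\eta|^2$. We show that the remaining coefficient of $|\xi|^2$ is positive for $r>1$, and that the contribution of $f$ is nonnegative.

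*Case 1: $h$ has zero $\tau$-average.* Take $\vartheta=0$. We have $\nabla_\tau=\mathcal L_{\partial_\tau}+\frac12V'\mathsf J$, where $\mathsf J$ generates rotations of the $(r,\tau)$-plane. The nonzero frequencies have modulus at least $q/2$. After integration, the $\tau$-derivative therefore contributes at least
$$\frac{q^2}{4V}f^2+\frac{(q-V')^2}{4V}|\xi|^2 .$$
Together with (3.3) for $c=q$, this handles $\xi$. Since $1-t\le\frac q2(r^2-1)$,
$$\frac{q^2-V'^2}{4V}\ge\frac1{r^2}\Big(\frac{q^2}4(1+t)+\frac q2\Big).$$
Apply (3.4) to $f$ with $c=q+\frac12$ and subtract the curvature term. The remaining coefficient of $f^2/r^2$ is affine in $t$. It equals $(q^2-1)/4$ at $t=0$ and $\frac32q(q-1)$ at $t=1$, so it is nonnegative.

*Case 2: $h$ is $\tau$-invariant, with only trivial and standard $SO(n-1)$-types.* Take $\vartheta=0$. The $\tau$-derivative contributes $V'^2|\xi|^2/(4V)$, so (3.3) with $c=q$ again handles $\xi$.

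Expand $f$ in spherical harmonics. For each radial coefficient $\phi$,
$$\int V\phi_r^2\,r^{n-2}dr=q\int_0^1(1-t)\phi_t^2\,dt,\qquad \int\frac t{r^2}\phi^2r^{n-2}dr=\frac1q\int_0^1\phi^2\frac{dt}t .$$
The operator $-t\,\partial_t(1-t)\partial_t$ has polynomial eigenfunctions divisible by $t$, of each degree $l\ge1$, with eigenvalues $l^2$. They are complete in $L^2(dt/t)$. By (3.2), $\phi$ is orthogonal to the first one, which is $t$. Thus $\int Vf_r^2\ge4q^2\int tr^{-2}f^2$. This suffices because $4q^2\ge q(q+3)$.

*Case 3: $h$ is $\tau$-invariant and contains neither of these types.* On each sphere, $\int|\nabla''f|^2\ge2(q+2)r^{-2}\int f^2$. The $\tau$-derivative allows us to apply (3.4) to $\xi$.

If $q\ge3$, take $\vartheta=q/(q+2)$. Inequality (3.3) with $c=q+1$ leaves the coefficient $(q-1)(1-t)$ for $f^2/r^2$. Since $\frac n{n-2}\le\frac q2$, inequality (3.4) with $c=q/2$ leaves at least $(q^2-q)t$ for $|\xi|^2/r^2$.

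If $q=1$ or $2$, take $\vartheta=3qt/(2q+4)$, and $c=q$ in both inequalities. The remaining coefficient of $f^2$ is zero. Since $V<1-\vartheta$, the loss in (3.5) in the coefficient of $|\xi|^2/r^2$ is strictly less than $t$ for $q=1$, and than $5t/4$ for $q=2$. The available coefficient is $(2q^2-q)t$, which suffices.

In each case $Q(h)\ge0$, and equality forces $\xi=\eta=0$. Then $|\nabla''h|^2=|\nabla''f|^2+nVr^{-2}f^2$. The last term has not been used, so $f=0$ as well. ∎

## 4. The Dehn filling

We work in one cusp and drop the index $j$. The cusp is $(0,1]\times\mathbb R^{n-1}/\Lambda$, with metric $d\varrho^2/\varrho^2+\varrho^2g_{\rm flat}$. Put
$$\theta_0=\frac{4\pi}{n-1},\qquad z_L=\frac{|\sigma|}{\theta_0}\asymp L,\qquad z=z_L\varrho .$$
Choose linear coordinates $(\theta,y)\in\mathbb R\times\mathbb R^{n-2}$, orthonormal for $z_L^{-2}g_{\rm flat}$, in which $\sigma=(\theta_0,0)$. Replace the cusp by
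$$g_1=U^{-1}dz^2+U\,d\theta^2+z^2|dy|^2,\qquad U=z^2-\chi(2z/z_L)\,z^{3-n},\qquad1\le z\le z_L .$$
The $\theta$-circle closes up smoothly along the *core* $\{z=1\}$. This defines a metric $g_1$ on $N_L$. Let $\rho$ be the distance to the cores, and set $z=L$ outside the filled cusps.

The region $z\le z_L/2$ is a quotient by $\Lambda/\mathbb Z\sigma$ of a region in the Einstein manifold $X=\mathbb R^2\times\mathbb R^{n-2}$ defined by $U=z^2-z^{3-n}$. The tensor $E(g_1)$ is supported where $z\asymp L$, and it is $O(L^{1-n})$ with all derivatives.

**Lemma 4.** *Suppose that $h$ is smooth, $Ph=0$ and $|h|+|\nabla h|\lesssim z^{-b}$. Then $h=0$ in each of the following cases.*

1. *The manifold is $N$, with $z=\varrho$ in the cusps and $z=1$ elsewhere.*
2. *The manifold is hyperbolic space $dz^2/z^2+z^2g_{\mathbb R^{n-1}}$, $0<z<\infty$, and $h$ is translation invariant.*
3. *The manifold is $X$, and $h$ is invariant under translations in $\theta$ and $y$.*

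*Proof.* (1) Since $2b<n-1$, we have $h\in H^1$. On pure-trace tensors $P=\Delta+2(n-1)$. On trace-free tensors $P=\Delta-2$, and Koiso's Bochner formula gives $\int|\nabla h|^2\ge n\int|h|^2$. Hence $h=0$.

(2) On orthonormal components $P$ acts as $-(z\partial_z)^2-(n-1)z\partial_z+c$. Here $c=0$ on the tangential trace-free part, $c=n$ on the mixed part, and $c=2(n-1)$ on the rest. Solutions are sums of powers $z^\gamma$ with $\gamma\notin(1-n,0)$. No nonzero such sum is $O(z^{-b})$ on $(0,\infty)$.

(3) By (1.2) and the maximum principle, $h$ is TT. It therefore solves the linearized Einstein equation. Write the metric as $d\rho^2+A^2d\theta^2+z^2|dy|^2$, put $J=Az^{n-2}$, and let primes denote $\partial_\rho$.

For the Killing fields $Z=\partial_\theta,\partial_{y_i}$, the one-form $h(Z,\cdot)$ is divergence-free. So $Jh(Z,\partial_\rho)$ is constant. It vanishes at the core, hence everywhere.

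By $O(2)\times O(n-2)$ symmetry, each orthonormal $\theta y$-component and trace-free $yy$-component satisfies a scalar equation of the form $(Jf')'=\mathcal V(\rho)f$. The TT Lie derivatives $A^2d\theta\,dy_1$ and $z^2dy_1dy_2$ give solutions $f_0=A/z$ and $f_0=1$ of these equations. The Wronskian $J(ff_0'-f'f_0)$ is constant and vanishes at the core. So $f$ is a multiple of $f_0$, and decay forces $f=0$.

For the remaining diagonal part put $f=\frac12\int_0^\rho h_{\rho\rho}$. Then
$$h-\mathcal L_{f\partial_\rho}g=2\gamma_1A^2d\theta^2+2\gamma_2z^2|dy|^2,$$
with $\gamma_1(0)=0$ by smoothness. The Einstein equations for metrics of this form include
$$(JA'/A)'=(Jz'/z)'=(n-1)J,\qquad\text{and hence}\qquad J''=(n-1)^2J.$$
Linearizing the last equation and using $J(0)=0$ shows that $\gamma=\gamma_1+(n-2)\gamma_2$ is constant. Linearizing the first two gives $(J\gamma_i')'=0$. So both $\gamma_i$ are constant, and $\gamma_1=0$.

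The condition $\mathrm{tr}\,h=0$ reads $(Jf)'=-\gamma J$. Hence the $\theta\theta$-component $2fA'/A$ of $h$ tends to $-2\gamma/(n-1)$. Decay forces $\gamma=0$, and so $h=0$. ∎

**Proposition 5.** *For large $L$ there is a metric $g_2$ on $N_L$ with $E(g_2)=0$ and $|\nabla^l(g_2-g_1)|\le C_lL^{-1}$ for all $l$. Moreover, for some $c>0$,*
$$\mathcal S(g_2)=-2(n-1)\mathrm{Vol}(N)+(c+o(1))L^{1-n}. \tag{4.1}$$

*Proof.* Take $\hat g=g_1$, $s=1$, $w=\mu=z^{-b}$ and $\mathcal O=0$. If (2.4) fails, there is a sequence $L\to\infty$ with $\|h\|_2=1$ and $\|Ph\|_0\to0$. By (2.3) there are points $x_L$ at which $z^b|h|$ is bounded below. After passing to a subsequence, and to the natural covers in the last two cases, $z(x_L)^bh$ converges to a nonzero solution:

- on $N$, if $z(x_L)\asymp L$;
- on hyperbolic space, if $1\ll z(x_L)\ll L$;
- on $X$, if $z(x_L)$ is bounded.

In the last two cases the limit is translation invariant, because the level tori have diameter $O(z/L)$. This contradicts Lemma 4.

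Lemma 2 now gives $h$ with $\|h\|_2\lesssim L^{b+1-n}\le L^{-9/5}$, and (2.6) gives $\omega=0$. Put $g_2=g_1+h$. Elliptic regularity gives the higher derivative bounds, and (2.7) gives $\mathcal S(g_2)=\mathcal S(g_1)+o(L^{1-n})$.

In a filled cusp, $dv=z^{n-2}dz\,d\theta\,dy$ and $\mathrm{scal}=-n(n-1)+z^{2-n}\partial_z^2(\chi z)$. The coordinate volume of the torus is $A_L=z_L^{1-n}\mathrm{vol}(\mathbb R^{n-1}/\Lambda)$. The extra scalar curvature contributes $-A_L$ to $\mathcal S$, and removing $\{z<1\}$ from the hyperbolic cusp contributes $2A_L$. Summing over the cusps proves (4.1). ∎

## 5. Inserting the black holes

Let $K$ be the Killing field of $g_1$ whose time-one flow is $v$. In the coordinates above, $v=(\theta_v,y_v)$ with
$$\theta_v=\frac{\theta_0\langle v,\sigma\rangle}{|\sigma|^2}=\frac{\theta_0}L+O(L^{-2}),\qquad |y_v|=\frac{\theta_0|u\wedge v|}{|\sigma|^2}=\frac{c_0}{L^2}+O(L^{-3}),$$
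where $c_0>0$ depends on the cusp. For a point $p$ with $\rho(p)\le2/L$, put $\varepsilon=|K(p)|/\beta$. Then
$$L^2\beta\varepsilon=\big(c_0^2+4\pi^2L^2\rho(p)^2\big)^{1/2}+O(L^{-1}). \tag{5.1}$$
Choose a $g_1$-orthonormal basis $(e_i)$ of $K(p)^\perp$. Let $\Phi_p(\tau,x)$ be the image of $\exp_p(\varepsilon\sum x_ie_i)$ under the time-$\tau/\beta$ flow of $K$.

**Lemma 6.** *There is $c_1>0$ such that $\Phi_p$ embeds $(\mathbb R/\beta\mathbb Z)\times\{|x|\le3c_1L\}$. The coefficient matrix of $\varepsilon^{-2}\Phi_p^*g_1$ is $G(x/L)$, with $G(0)=\mathrm{Id}$. The charts and the function $G$ are uniformly smooth in $x/L$, in the frame, and in $p$, when $p$ is measured using $L^2g_1$.*

*Proof.* Lift to $X$ and multiply the metric by $L^2$. At bounded distance from the core the metric converges smoothly to the Euclidean one. If $y_1$ points along $y_v$, then $LK$ converges to the screw field $2\pi\partial_\varphi+c_0\partial_{y_1}$, where $\varphi$ is the polar angle in $\mathbb R^2$.

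The lifted orbits are therefore helices of uniformly bounded geometry, along which $y_1$ increases at a definite rate. They have embedded tubes of a uniform radius, on which $(\tau,x)/L$ are uniformly regular coordinates.

It remains to separate distinct lifts of one orbit. The projection $X\to\mathbb R^{n-2}/\mathbb Ry_v$ does not increase distances. It maps the lifts to distinct points of a translate of the lattice $z_L^{-1}\,\mathrm{pr}_{\{u,v\}^\perp}\Lambda$. So distinct lifts are at distance $\gtrsim L^{-1}$ before rescaling. ∎

By Lemma 6 and Proposition 5, the tensor $e_p=\varepsilon^{-2}\Phi_p^*g_2-g_0$ satisfies
$$|e_p|\lesssim(1+|x|)/L,\qquad|\partial^le_p|\le C_l/L\quad(l\ge1). \tag{5.2}$$

Put $R=\log L$. Let $g^R$ be the metric on $S$ obtained by replacing $V$ with $1-\chi(r/R)r^{-q}$.

From now on $p=(p_1,\dots,p_k)$ consists of one point in each filled cusp. In each cusp remove $\Phi_{p_j}(\{|x|\le1\})$, and attach $\{r<3c_1L\}\subset S$ using $\Phi_{p_j}$. The resulting manifold $M_p$ is diffeomorphic to $M_L$. Define
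$$g_p=\varepsilon_j^2\big(g^R+(1-\chi(r/R))\,e_{p_j}\big)$$
on the $j$-th attached piece, and $g_p=g_2$ elsewhere. Thus $g_p=\varepsilon_j^2g_S$ for $r\le R$, and $g_p=g_2$ for $r\ge2R$. Up to canonical isometry, the construction does not depend on the frames.

On $\{r\le c_1L\}$ put $s=L^{-2}r$ and $z=1$. Elsewhere put $s=\min(1,\rho+L^{-1})$. Define
$$w=\big((L^2s)^{-a}+L^{\frac14-a}\big)z^{-b},\qquad \mu=s^{-2}\big((L^2s)^{-a}+L^{\frac14-a}s^{\frac14}\big)z^{-b}.$$
These weights satisfy (2.2), because $a\ge\frac12$ and the bracket in $\mu$ is at least $L^{-a}$. On $\{r\le3R\}$ we have $w\asymp r^{-a}$ and $\mu\asymp L^4r^{-a-2}$. The curvature is $O(L^4r^{-q-2})$ on $\{r\le2R\}$ and bounded elsewhere, and its derivatives satisfy the hypothesis of Section 2.

The error $E(g_p)$ equals $(n-1)g_p$ for $r\le R$. It is $O(L^4R^{-q-2})$ in the scaled Hölder norm for $R\le r\le2R$, and it vanishes elsewhere. Hence
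$$\|E(g_p)\|_0\lesssim R^{-1/4},\qquad\int|E(g_p)|\,w\lesssim L^{4-2n}. \tag{5.3}$$
We also have
$$\int w^3s^{-2}\lesssim L^{4-2n}. \tag{5.4}$$
Indeed, the region $r\le c_1L$ contributes at most a constant times
$$L^{4-2n}\int_1^{c_1L}\big(r^{-3a}+L^{\frac34-3a}\big)r^{q-1}dr .$$
Since $3b>n-1$, the rest contributes $O(L^{\frac34-3a}L^{1-n}\log L)$. Both are $O(L^{4-2n})$ because $\frac34-3a+q\le-\frac12$.

Finally, $\mathrm{scal}(g^R)=r^{2-n}\partial_r^2(r\chi(r/R))$ has integral $-\beta|S^{n-2}|$. With (5.2) this gives
$$\mathcal S(g_p)=\mathcal S(g_2)-\beta|S^{n-2}|\sum_j\varepsilon_j^{n-2}+o(L^{4-2n}). \tag{5.5}$$

## 6. The linear estimate

A scalar barrier controls the region between the scales $L^{-2}$ and $1$. Sets of the form $\{\rho\le\text{const}\}$ are understood to contain the black holes.

**Lemma 7.** *There are a constant $\rho_1>0$ and a function $\psi$ on $\{\rho\le\rho_1\}\subset M_p$ with $\psi\asymp w$ and $\Delta\psi\gtrsim\mu$. Consequently, for all functions $\phi$ on $M_p$,*
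$$\int\frac\mu w\,\phi^2\lesssim\int(|\nabla\phi|^2+\phi^2). \tag{6.1}$$

*Proof.* Put $\psi_1=\chi(r/(c_2L))\,r^{-a}$, with $c_2\le c_1$ small. On $R\le r\le c_2L$, the metric $\varepsilon^{-2}g_p$ differs from $g_0$ by $O(c_2)+o(1)$ in the scale-invariant $C^1$ norm. Using (3.1) and $0<a<q$, we obtain
$$\Delta\psi_1\gtrsim L^4r^{-a-2}\asymp\mu\qquad\text{on }\{r\le c_2L\}.$$
On $c_2L\le r\le2c_2L$ we have $|\Delta\psi_1|\lesssim L^{2-a}\asymp\mu$.

Next put $\tilde\rho=(\rho^2+L^{-2})^{1/2}$ and $\psi_2=L^{\frac14-a}(2-\tilde\rho^{1/4})$. Extend $\psi_2$ over each black hole by interpolating, on $2\le r\le3$, to its value at $p_j$. We have
$$(\partial_\rho^2+\rho^{-1}\partial_\rho)\tilde\rho^{1/4}\ge\tfrac1{16}\tilde\rho^{-7/4}.$$
Replacing this planar operator by $-\Delta_{g_2}$ causes a relative error $O(\rho^2+L^{-1})$. So for small $\rho_1$, outside $\{r\le2R\}$,
$$\Delta\psi_2\gtrsim L^{\frac14-a}\tilde\rho^{-7/4}.$$
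The right side is comparable to $\mu$ outside $\{r\le c_2L\}$.

On $\{r\le2R\}$, the first two derivatives of $\psi_2$ with respect to $g_S$ are $O(L^{-1-a})$. Hence $|\Delta\psi_2|\lesssim L^{3-a}=o(\mu)$ there. Thus $\psi=\psi_1+C\psi_2$ works for a large fixed $C$.

For $\phi$ supported in $\{\rho<\rho_1\}$, we have $\int|\nabla\phi|^2\ge\int\phi^2\Delta\psi/\psi$. Since $\mu\asymp w$ on $\{\rho\ge\rho_1/2\}$, a cutoff gives (6.1). ∎

Let $\mathcal O$ be spanned by the covariant tensors $\chi(r)\kappa_i$ on the $k$ black holes. They are trace-free and supported in $\{r\le2\}$. The matrix $\int_S\chi(r)\langle\kappa_i,\kappa_l\rangle$ is positive definite.

**Proposition 8.** *For large $L$, estimate (2.4) holds for $\hat g=g_p$, uniformly in $p$.*

*Proof.* Otherwise there is a sequence $L\to\infty$ with
$$h\in\mathcal O^\perp,\qquad\|h\|_2=1,\qquad Ph=f+\mathbf o,\qquad\|f\|_0\to0 .$$
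On the support of $\mathbf o$ we have $s^2\mu\asymp w$, so $\|\mathbf o\|_0$ is bounded.

*The black holes.* On each black hole, a subsequence of $\varepsilon^{-2}h$ converges locally to some $h_\infty\in\mathcal D$ with $Ph_\infty=\mathbf o_\infty$. Pairing with the $\kappa_i$ and integrating by parts gives $\mathbf o_\infty=0$. Proposition 3 and the orthogonality conditions then give $h_\infty=0$. Thus $\|\mathbf o\|_0\to0$, and $|h|/w\to0$ uniformly on $\{r\le r_0\}$ for every fixed $r_0$.

*The outer region.* For every fixed $\rho_0>0$, we claim that $|h|/w\to0$ uniformly on $\{\rho\ge\rho_0\}$. If not, apply the limit argument of Proposition 5 to $L^{a-\frac14}h$. The only change is that a limit on $X$ is first obtained away from the core. It is bounded by $Cz^{-b}$, because $L^{a-\frac14}w\to z^{-b}$ at each fixed $\rho>0$. A bounded solution of $Ph=0$ extends smoothly across a submanifold of codimension two. So Lemma 4 again gives a contradiction.

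*The intermediate region.* Let $\Omega=\{\rho\le\rho_0\}\setminus\{r<r_0\}$, with $\rho_0\le\rho_1$ and $r_0\ge2$. The curvature bounds and the inequality $w/\mu\lesssim s^{7/4}$ give
$$|\mathrm{Rm}|\,w\lesssim\big(r_0^{-q}+\rho_0^{7/4}+o(1)\big)\mu\qquad\text{on }\Omega.$$
By Kato's inequality, $\Delta|h|\le|f|+C|\mathrm{Rm}||h|$ weakly on $\Omega$. We have shown that $|h|/w\to0$ on $\partial\Omega$. Comparison with $\psi$ therefore gives
$$\sup_\Omega|h|/w\lesssim r_0^{-q}+\rho_0^{7/4}+o(1),$$
with a constant independent of $r_0$ and $\rho_0$.

Since $r_0$ can be arbitrarily large and $\rho_0$ arbitrarily small, $\sup|h|/w\to0$ on $M_p$. By (2.3), $\|h\|_2\to0$, a contradiction. ∎

## 7. Proof of Theorem 1

Lemma 2, Proposition 8 and (5.3) give $h_p\in\mathcal O^\perp$ with
$$\mathcal N(h_p)=\mathbf o_p\in\mathcal O,\qquad\|h_p\|_2\lesssim R^{-1/4}.$$
We have $|E|+|\nabla h_p|^2\le o(1)\,\mu/w$. So (2.6) and (6.1) give, for $\omega=Bh_p$,
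$$\int\Big(|\nabla\omega|^2+\frac\mu w|\omega|^2\Big)\lesssim\int|\mathbf o_p|^2. \tag{7.1}$$
In particular, **$g_p+h_p$ is Einstein if $\mathbf o_p=0$.**

### The reduced action

Let $W(p)=F(h_p)$, with reference metric $g_p$. Fix a smooth function $\zeta(r)$ equal to $0$ for $r\le2$ and to $1$ for $r\ge3$. For $p'$ sufficiently near $p$, identify $M_p$ with $M_{p'}$ by the map
$$\Psi_{p'}=\mathrm{id}+\zeta\,(\Phi_{p'}^{-1}\Phi_p-\mathrm{id})$$
in the Schwarzschild coordinates. This map is the identity of $S$ on $\{r\le2\}$, and the identity of $N_L$ outside $\{r\le3\}$.

On $\{r\le2\}$ the metric changes only by a constant factor on each black hole. So under this identification $\mathcal O$ and $\mathcal O^\perp$ do not depend on $p'$. By the implicit function theorem, $h_p$ and $W$ depend smoothly on $p$.

By (2.7) and (5.3)–(5.5), uniformly in $p$,
$$W(p)=\mathcal S(g_2)-\beta|S^{n-2}|\sum_j\varepsilon_j^{n-2}+o(L^{4-2n}). \tag{7.2}$$
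Maximize $W$ over the compact set where $\rho(p_j)\le1/L$ for all $j$. By (5.1) and (7.2), moving a point $p_j$ from $\rho=1/L$ to the core strictly increases $W$ when $L$ is large. So the maximum is an interior critical point.

**Proposition 9.** *For large $L$, we have $\mathbf o_p=0$ at every interior critical point of $W$.*

*Proof.* Suppose that $\lambda=\|\mathbf o_p\|_0>0$ at critical points along a sequence $L\to\infty$. Work on a black hole where this norm is attained, with the rescaled metric $\bar g=\varepsilon^{-2}g_p$, and put $\bar h=\varepsilon^{-2}h_p$. We keep the covariant tensors $\omega$, $\mathbf o_p$ and $\mathcal T=\mathbf o_p-2I\delta^*\omega$ unchanged; note that $\omega=B_{\bar g}\bar h$. In the metric $\bar g$, (7.1) gives
$$\int_{r\le3R}\big(|\nabla\omega|^2+r^{-2}|\omega|^2\big)\lesssim\lambda^2. \tag{7.3}$$
Restrict $\mathcal T/\lambda$ to $\{r\le3R\}$ and extend it by zero. A subsequence converges weakly in $L^2(S)$ to
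$$\mathcal T_\infty=\mathbf o_\infty-2I\delta^*\omega_\infty .$$
Here $\nabla\omega_\infty$ and $\omega_\infty/r$ are square-integrable, and $\mathbf o_\infty$ is a **nonzero** combination of the $\chi(r)\kappa_i$.

By (2.5) and diffeomorphism invariance, $\int\langle\mathcal T,\mathcal L_Z(\bar g+\bar h)\rangle=0$ for compactly supported $Z$. Since $\bar h\to0$ in $C^1$,
$$\int_S\langle\mathcal T_\infty,\mathcal L_Zg_S\rangle=0. \tag{7.4}$$
By cutting off, (7.4) also holds whenever $|Z|+r|\nabla Z|=O(r^{-q})$, because $r^{-q-1}\in L^2(S)$.

We now use criticality to prove (7.4) for $Z=\zeta\partial_i$. Move the centre of this black hole along the curve $t\mapsto\Phi_p(0,t\,\mathbf e_i)$, where $\mathbf e_i$ is the $i$-th coordinate vector. Choose the frames uniformly smoothly with respect to $L^2g_1$. By Lemma 6, at $t=0$ and on $\{r\le3R\}$,
$$\dot\varepsilon/\varepsilon=O(L^{-1}),\qquad\dot e_p=O(R/L),\qquad\dot\Psi=-\zeta\partial_i+O(R/L),$$
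with the same error bounds for derivatives. Let $\dot g$ be $\varepsilon^{-2}$ times the derivative of the pulled-back reference metric. It is supported in $\{r\le2R\}$, and
$$\dot g=-\mathcal L_{\zeta\partial_i}g^R+O(R/L).$$
Since $R=\log L$, it follows that $|\dot g|+r|\nabla\dot g|\lesssim r^{-q-1}$, and that $\dot g\to-\mathcal L_{\zeta\partial_i}g_S$ strongly in $L^2(S)$.

The derivative of $W$ has three terms.

- The variation of $h_p$ contributes zero, because it lies in $\mathcal O^\perp$.
- By (2.5), the variation of the reference metric in $\mathcal S$ contributes $-\frac12\varepsilon^{n-2}\int\langle\mathcal T,\dot g\rangle$.
- The variation of the reference metric in $\frac12\int|Bh|^2$ contributes at most $C\varepsilon^{n-2}$ times
$$\int|\omega|\big(|\dot g||\nabla\bar h|+|\nabla\dot g||\bar h|\big)\lesssim\|h_p\|_2\int_{r\le2R}\frac{|\omega|}r\,r^{-q-1}=o(\lambda),$$
where we used (7.3).

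The sum is zero. Dividing by $\lambda\varepsilon^{n-2}$ and passing to the limit gives (7.4) for $Z=\zeta\partial_i$.

Since $\nabla H_i-\zeta\partial_i=O(r^{-q})$, with derivative $O(r^{-q-1})$, equation (7.4) holds for $Z=\nabla H_i$. That is, $\int\langle\mathcal T_\infty,\kappa_i\rangle=0$. As $\kappa_i$ is TT and square-integrable, and $\omega_\infty/r\in L^2$, integration by parts gives $\int\langle I\delta^*\omega_\infty,\kappa_i\rangle=0$. Hence $\int\langle\mathbf o_\infty,\kappa_i\rangle=0$ for all $i$. This forces $\mathbf o_\infty=0$, a contradiction. ∎

### Conclusion of the proof

At a maximum of $W$, the metric $g_L=g_p+h_p$ is therefore Einstein. By construction it converges to the hyperbolic metric on compact subsets of $N$. Since $\omega=0$, we have $W(p)=-2(n-1)\mathrm{Vol}(g_L)$. The volume formula follows from (4.1) and (7.2), because $L^{4-2n}=o(L^{1-n})$.

On each black hole, $\varepsilon_j^{-2}g_L\to g_S$ locally in $C^2$. By Proposition 3 there are $k$ disjointly supported tensors $h$ with $\int\langle P_{g_L}h,h\rangle<0$. So $P_{g_L}$ has at least $k$ negative eigenvalues. The operators on the right sides of (1.2) are positive, so the corresponding eigentensors are TT. This proves Theorem 1. ∎

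## 8. Applications

### Proof of Theorem A

Take the principal congruence subgroups of large prime level $\ell$ in the nonuniform lattice $SO^+(n,1;\mathbb Z)$. They are neat, so the quotients are manifolds with torus cusps. Their indices grow like $\ell^{n(n+1)/2}$, while the indices of their cusp subgroups are $O(\ell^{n-1})$. The number of cusps therefore tends to infinity. Apply Theorem 1. ∎

### Proof of Theorem B

Let $n=4$, and let $Z$ be the Dehn filling of $N$ along the slopes $v_j$.

**Lemma 10.** *Suppose that $Z$ is simply connected, and let $Y$ be $S^2\times S^2$ or $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$. The $u_j$ can be chosen so that $M_L$ is diffeomorphic to $Z\#kY$ for every even $L$.*

*Proof.* In one cusp, complete $\sigma,v$ to a basis $\sigma,v,\nu$ of $\Lambda$. The filling is $S^1_v\times(D^2\times S^1_\nu)$, with $\partial D^2=\sigma$. Regard $D^2\times S^1_\nu$ as the exterior of an unknot in $S^3$, with longitude $\sigma$ and meridian $\nu$. After surgery on a $v$-orbit, this piece becomes the exterior of $S^1_v\times(\text{unknot})$ in
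$$(S^1_v\times B^3)\cup(D^2\times S^2)=S^4 .$$
With $S^4\subset\mathbb C^2\times\mathbb R$, this is the standard torus $\{|z_1|=|z_2|,\ t=0\}$.

The involution $(z_1,z_2,t)\mapsto(z_2,z_1,-t)$ preserves the exterior of this torus. On the boundary it exchanges $\sigma$ and $v$ and rotates the $\nu$-circle. We may therefore exchange the roles of $\sigma$ and $v$. Thus $M_L$ is also obtained from $Z$ by surgery on one $\sigma_j$-orbit in each cusp, with the invariant framing.

Take this orbit on the core torus in $Z$. It is then a $u_j$-circle, and its framing is the $u_j$-invariant framing twisted $L$ times. Framings of a circle in a four-manifold are classified by $\pi_1SO(3)=\mathbb Z/2$. For even $L$ the framing class is independent of $L$, and replacing $u_j$ by $u_j+v_j$ changes it.

Since $Z$ is simply connected, the circles are isotopic to standard circles in disjoint balls. The two framings give connected sum with $S^2\times S^2$ and with $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ [GS, §5.2]. ∎

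We use the following result of Ivanšić [Iv], in the form proved by Martelli [Ma, Theorem 1 and §1]. *There is a hyperbolic four-manifold of volume $8\pi^2/3$, with five torus cusps, that has a Dehn filling diffeomorphic to $S^4$. Any two of the five core tori form a split link of standard tori.*

Let $Z$ be the $m$-fold cyclic cover of $S^4$ branched over the first torus. This torus is a principal orbit of the standard $T^2$-action. The action lifts to $Z$, with orbit space a $2m$-gon whose edges have alternating isotropy $(1,0)$ and $(0,1)$. Hence $Z\cong\#(m-1)(S^2\times S^2)$; see [OR] or [CS, §2.1].

Each of the other four tori lies in a ball disjoint from the first, so it lifts to $m$ tori. Thus $Z$ is a Dehn filling of a hyperbolic manifold $N$ with $k=4m+1$ torus cusps and volume $8\pi^2m/3$.

Since $(m-1)+(4m+1)=5m$, Lemma 10 gives $M_L\cong M$ for all even $L$. In the non-spin case we use
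$$(S^2\times S^2)\#\overline{\mathbb{CP}}{}^2\cong\mathbb{CP}^2\#2\overline{\mathbb{CP}}{}^2.$$
Theorem 1 supplies the metrics, and along a subsequence their volumes strictly increase to $\mathrm{Vol}(N)$.

The scalar curvature is locally constant on the moduli space of unit-volume Einstein metrics [Be, 12.52]. This proves (1). Statement (2) follows because $\#l(S^2\times S^2)$ has a positive Einstein metric for every $l\ge2$ [Oz, Theorem 1.1]. ∎

### Proof of Theorem C

There is a finite-volume right-angled polytope in $\mathbb H^5$ dual to the five-dimensional demicube [PV, IMM]. Its combinatorics are as follows.

- Its $16$ facets are labelled by the group $A$ of even-weight vectors in $\mathbb F_2^5$.
- Two facets are adjacent unless their labels differ by one of the vectors $d_i=(1,1,1,1,1)-\mathbf e_i$.
- Its ten ideal vertices correspond to the sets $\mathcal I=\{x\in A:x_i=c\}$. The link of such a vertex is a four-cube, whose opposite facets are the four pairs $\{x,x+d_i\}\subset\mathcal I$.

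Let $\Gamma$ be the graph on $A$ whose edges are the non-adjacent pairs. Each edge lies in exactly one $\mathcal I$.

Let $N$ be the quotient of $\mathbb H^5$ by the commutator subgroup of the reflection group, which is torsion-free. By the Coxeter presentation, $\pi_1(N)$ is the fundamental group of the one-skeleton of the cube $[0,1]^A$ with the squares of adjacent pairs filled in. It is therefore normally generated by the boundaries of the remaining squares, whose types are the edges of $\Gamma$.

The cusps of $N$ are four-tori, indexed by pairs $(\mathcal I,\epsilon)$ with $\epsilon\in\mathbb F_2^{A\setminus\mathcal I}$. Up to orientation, the free homotopy class of a square of type $e\subset\mathcal I$ depends only on its position $\epsilon$ outside $\mathcal I$. Call this class $[e,\epsilon]$. The four classes $[e,\epsilon]$ with $e\subset\mathcal I$ form a basis of the cusp lattice. By (1.1) and Theorem 1, it suffices to choose two of them at each cusp so that killing the chosen classes kills all the others.

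Suppose that $e=\{x,y\}$ and $e'=\{x,y'\}$ are distinct edges of $\Gamma$, with $e\subset\mathcal I$. Then $y'\notin\mathcal I$, and the facets $y,y'$ are adjacent. The three-cube in the directions $x,y,y'$ gives the following rule:

> If all squares of type $e'$ are trivial, then the triviality of $[e,\epsilon]$ is unaffected by changing the $y'$-coordinate of $\epsilon$.

In that situation all squares of type $e$ become trivial once we kill those with $\epsilon$ of even weight, or those with $\epsilon$ of odd weight.

Fix $\mathcal I_0=\{x_1=0\}$ and an edge $e_0\subset\mathcal I_0$. For each $\mathcal I\ne\mathcal I_0$, choose two of its edges at the even cusps and the other two at the odd cusps. At every cusp over $\mathcal I_0$, choose $e_0$ and one of the other three edges, using each of these three at least once.

The vectors $d_2,\dots,d_5$ span $A$, so $\Gamma$ remains connected when those three edges are deleted. Starting from $e_0$, the rule kills all squares of every type except possibly those three. For each of the three, the eight neighbouring edges end in all eight points of $A\setminus\mathcal I_0$. So one trivial square of that type makes them all trivial. Hence $\pi_1(M_L)=1$. ∎
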